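\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{MainTheorem}{Main Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\bbZ{\mathbb{Z}}\def\bbQ{\mathbb{Q}}\def\bbA{\mathbb{A}}\def\bbP{\mathbb{P}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cP{\mathcal{P}}\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}\def\cZ{\mathcal{Z}}\def\DML{\mathcal{DM}}
\def\fe{\mathfrak{e}}\def\one{\mathbf{1}}\def\Ztr{\bbZ_{\mathrm{tr}}}
\def\Hom{\mathrm{Hom}}\def\Homi{\underline{\Hom}}\def\Mod{\mathrm{Mod}}
\def\Sm{\mathrm{Sm}}\def\Sp{\mathrm{Sp}}\def\D{\mathrm{D}}
\def\op{\mathrm{op}}\def\Id{\mathrm{id}}\def\mot{\mathrm{mot}}\def\ra{\rightarrow}
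\def\colim{\mathop{\mathrm{colim}}}

\begin{document}
\title{Levine's motivic comparison theorem over a general base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The triangulated categories of motives of Levine and of Voevodsky were shown to be equivalent by Levine over a field of characteristic zero, and by Ivorra over a perfect field with rational coefficients. We prove that they are anti-equivalent, as triangulated tensor categories with integral coefficients, over every reduced separated noetherian scheme of finite dimension. Neither resolution of singularities nor alterations are used.
\end{abstract}

\section*{Introduction}

In \cite{Lev} Levine attaches to a reduced noetherian scheme $S$ a triangulated tensor category $\DML(S)$. It is presented by generators and relations, and its generating morphisms are pull-backs and classes of cycles equidimensional over $S$. Voevodsky's category $DM_{gm}$ \cite{Voe}, defined over a general base in \cite{IvoA,CD}, is built from finite correspondences instead.

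When $S$ is the spectrum of a field of characteristic zero, the two categories are equivalent by \cite[Part I, Ch. VI, 2.5.5]{Lev}. Ivorra \cite{Ivo} has treated perfect fields of characteristic $p$, with rational coefficients for the whole categories and with integral coefficients for the parts generated by smooth projective schemes. Both proofs send $\bbZ_X$ to the dual of $M(X)$. Later results on duality, such as rigidity with $\bbZ[1/p]$-coefficients \cite{Bon,Kel,EK} or the recently announced resolution of singularities over perfect fields (see \cite[Remark 2]{PS}), bear on the coefficients allowed in this approach. They cannot carry it to a general base, since duals fail to exist already over the affine line (remark \ref{NoDual}). We remove the restrictions on both the base and the coefficients.

\begin{MainTheorem}
Let $S$ be a reduced separated noetherian scheme of finite Krull dimension. There is an equivalence of triangulated tensor categories with integral coefficients
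\[ \DML(S)^{\op}\xrightarrow{\ \Xi\ }DM_{gm}(S) \]
with isomorphisms $\Xi(\bbZ_X(n))\simeq M(X)(-n)$, for $n\in\bbZ$, natural in the smooth quasi-projective $S$-scheme $X$.
\end{MainTheorem}

Thus $S$ may be an imperfect field, singular, or of mixed characteristic. The remaining hypotheses are those under which the two categories are defined in \cite{Lev} and \cite{CD}. Composing $\Xi$ with duality, where duals exist, gives back the theorems of Levine and Ivorra (corollary \ref{Covariant}).

The paper has two parts. Part \ref{PartI} describes $\DML(S)$ in terms of modules over the graded algebra of relative cycles. In part \ref{PartII}, section \ref{SecCycles} identifies this algebra by means of a moving lemma valid over any base, and section \ref{SecComp} deduces the main result, which is theorem \ref{Main}. Two auxiliary statements are proved in the appendix.

\subsection*{Convention and notation}

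The scheme $S$ is as in the main result, $\Sm_S$ is the category of smooth quasi-projective $S$-schemes, and products and affine spaces are taken over $S$. We write $\cZ^n(X/S)$ for the Suslin--Voevodsky group of equidimensional relative cycles of codimension $n$ (see appendix \ref{AppCycles}) and $|\alpha|$ for the support of a cycle. The category $DM_{gm}(S)$ is that of compact objects in the stable category $DM(S)$ \cite[11.1.1, 11.1.13]{CD}.

A \emph{tensor $\infty$-category} is a presentably symmetric monoidal stable $\infty$-category. To \emph{invert} a set of maps in it is to divide by the localizing tensor ideal generated by their cones. If $G$ is a symmetric monoidal groupoid, functors from $G$ to a tensor $\infty$-category $\cC$ form a tensor $\infty$-category $\cC^G$ under Day convolution. We use $G=\bbZ$, and the groupoid $G=\Sigma$ of finite sets. The free object on $E$ in degree $n$ is written $E\{n\}$.

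From now on $\cC$ is the effective $\bbA^1$-derived $\infty$-category of Nisnevich sheaves of abelian groups on $\Sm_S$, without transfers. A scheme is identified with the object it represents. For $Z$ closed in $X$ we let $[X,Z]$ be the cone of $X\setminus Z\ra X$, and we put $T=\mathrm{Cone}(\infty\ra\bbP^1)\simeq[\bbA^1,0]$.

\part{}\label{PartI}

\section{The method}

The proofs in \cite{Lev,Ivo} construct a realization functor, compare morphisms out of the unit through higher Chow groups, and reach arbitrary morphisms by duality. The last two tools are missing over $S$, so we compare presentations of the two categories.

On Levine's side, the cycle classes are adjoined freely. This gives a projection formula on the level of complexes, and hence a category of modules over the algebra $\cZ$ of relative cycles. On Voevodsky's side one has modules over the algebra $\cK$ of finite correspondences to smash powers of $\bbP^1$. Both $\cZ^n$ and $\cK_n$ map to the presheaf of germs, along $X\times0$, of codimension $n$ relative cycles on $X\times\bbA^n$. We prove that both maps are motivic equivalences. The advantage of germs is that $X$ can be translated along \'etale coordinates, so no projection of $X$ or choice of general points is needed.

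\section{Levine's triangulated motives as modules}\label{SecLevine}

The construction of $\DML(S)$ is in \cite[Part I, Ch. I]{Lev} and is reviewed in \cite[\S2]{Ivo}. We state the facts about it that we use as they are needed.

\subsection*{Step 1: Presheaves on $\cL$}

An object of $\cL=\cL(S)$ is a pair $(X,f)$, where $f:X'\ra X$ is a morphism of $\Sm_S$ of the form $\Id_X\amalg f_1$.\footnote{Levine also allows $X'$ to be a localization of a smooth scheme. This changes nothing below.} A morphism $(Y,g)\ra(X,f)$ is a map $p:Y\ra X$ such that $pg=fq$ for some flat $q:Y'\ra X'$. Products of schemes make $\cL$ symmetric monoidal.

All presheaves are assumed to send disjoint unions to products. Let $\cP$ be the derived tensor $\infty$-category of abelian presheaves on $\cL$, and $h_{(X,f)}$ the representable objects. The cycles of $\cZ^n(X/S)$ in good position with respect to $f$ form a presheaf $\cZ^n$ on $\cL$. With the external product, $\cZ=(\cZ^n)_n$ is a commutative algebra in $\cP^{\bbZ}$.

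Let $\pi:\cL\ra\Sm_S$ be the forgetful functor. The restriction $\pi^*$ has a symmetric monoidal left adjoint $\pi_!$.

\begin{lemma}\label{Loc}
The functor $\pi_!$ identifies the derived $\infty$-category of presheaves on $\Sm_S$ with the one obtained from $\cP$ by inverting the maps $h_{(X,f)}\ra h_{(X,f\amalg g)}$.
\end{lemma}

\begin{proof}
Every $p:Y\ra X$ is a morphism $(Y,g)\ra(X,\Id\amalg pg)$. Hence $\pi^*h_X$ is the filtered colimit of the $h_{(X,f)}$ along the maps in question. So $\pi_!\pi^*h_X=h_X$, and the unit $h_{(X,f)}\ra\pi^*h_X$ is a filtered colimit of such maps. Both functors preserve colimits, and the lemma follows.
\end{proof}

Let $\lambda:\cP\ra\cC$ be $\pi_!$ followed by motivic localization. A map inverted by $\lambda$ is called a \emph{motivic equivalence}. We put $R=\lambda\cZ$, a commutative algebra in $\cC^{\bbZ}$. A cycle $\alpha\in\cZ^n(X/S)$ supported on $Z$ defines a unique map $\mathrm{Cone}(h_{(X\setminus Z,\Id)}\ra h_{(X,\Id)})\ra\cZ^n$, since $\cZ^n$ lies in degree zero. It therefore has a class $[X,Z]\ra R_n$. The origin of $\bbA^1$ gives a map $t:T\ra R_1$.

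\subsection*{Step 2: Cycle class maps}

Let $\cA_1$ be the additive tensor category generated by $\cL^{\op}\times\bbZ$, with disjoint unions as direct sums. Its generators are written $\bbZ_X(n)_f$ and its product $\times$. To obtain the DG tensor category $\cA_{\mot}$, Levine takes the universal commutative external product on $\cA_1$ and adjoins freely:
\begin{itemize}
\item an object $\fe$ such that $E(a)=\mathrm{End}(\fe^{\otimes a})$ is a free resolution of $\bbZ$ over $\bbZ[\mathfrak S_a]$;
\item morphisms $s:\fe^{\otimes k_s}\ra\bbZ_X(n)_f$, with $k_s\geq1$ and of degree at most $2n$. These are the cycle classes $[\alpha]:\fe\ra\bbZ_X(n)_f$, of degree $2n$, and successive homotopies. The first homotopies make $[\alpha]$ additive, natural and multiplicative.
\end{itemize}
We use the following two results.
\begin{itemize}
\item[(L1)] \cite[Part I, Ch. I, 3.1.5 and 3.4.2]{Lev} The product $\times$ extends to the full DG subcategory $\cA^*_{\mot}$ generated by the $\fe^{\otimes a}\otimes\Gamma$, with $a\geq0$ and $\Gamma\in\cA_1$. The tensor category $\DML(S)$ is the pseudo-abelian hull of the quotient of $\mathrm K^{\mathrm b}(\cA^*_{\mot})$ by the thick tensor ideal generated by five families of relations: homotopy, excision, Gysin, moving lemma and unit.
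\item[(L2)] \cite[Part I, Ch. I, 3.3.5]{Lev} The group $\colim_aH^i\Hom(\fe^{\otimes a}\otimes\one,\bbZ_X(n)_f)$, with transition maps given by the class $[1]$ of $S$, vanishes for $i\neq2n$. For $i=2n$ the map $\alpha\mapsto[\alpha]$ identifies it with $\cZ^n(X,f)$.
\end{itemize}

Replace each $\bbZ_X(n)_f$ by its shift $\bbZ_X(n)_f[2n]$. This introduces no signs and puts all morphisms in degrees $\leq0$. Then let $\cA=\cA_1^{\op}$ and $\cB=(\cA^*_{\mot})^{\op}$, and write $\fe$ for the object $\fe\otimes\one$ of $\cB$. The derived $\infty$-category $\D(\cB)$ of right DG modules is a tensor $\infty$-category, and $\D(\cA)=\cP^{\bbZ}$, with $\bbZ_X(n)_f[2n]$ corresponding to $h_{(X,f)}\{n\}$. The inclusion $\iota:\cA\ra\cB$ induces a symmetric monoidal functor $\iota_!$, whose right adjoint $\iota^*$ preserves colimits. The unit relation inverts the map $\epsilon:\one\ra\fe$ opposite to $[1]$.

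\begin{lemma}\label{Proj}
For $M\in\D(\cB)$ and $N\in\D(\cA)$, the map $\iota^*M\otimes N\ra\iota^*(M\otimes\iota_!N)$ is an equivalence.
\end{lemma}

\begin{proof}
Both sides preserve colimits, and the objects $\fe^a\otimes\iota_!x$ with $x\in\cA$ generate $\D(\cB)$. By two out of three we may take $M=\fe^a$ with $a\geq1$, and $N=x$.

Let $x_s\in\cA$ be the target of the adjoined morphism $s$. No $s$ has a factor from $\cA_1$ in its source or a factor $\fe$ in its target. Thus a morphism $\fe^{\otimes a}\otimes x\ra y$ of $\cA_{\mot}$ is a sum of composites of an element of $E(a)$, a map $s_1\otimes\dots\otimes s_r\otimes\Id_x$, an iterated external product and a morphism of $\cA_1$. Since the $s$ are adjoined freely, the only relations are reorderings of the $s_i$ (compare \cite[Part I, Ch. I, \S3.1]{Lev}). As graded groups, therefore,
\[
\cB(y,\fe^a\times x)=\bigoplus_r\Big(\bigoplus_{k_{s_1}+\dots+k_{s_r}=a}\cA(y,x_{s_1}\times\dots\times x_{s_r}\times x)\otimes\bbZ s_1\cdots s_r\otimes E(a)\Big)_{\mathfrak S_r}.
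\]
The stabilizer of a sequence $(s_1,\dots,s_r)$ embeds in $\mathfrak S_a$ by permutation of blocks, because $k_s\geq1$. So $E(a)$ is free over this stabilizer. The right hand side is then a direct sum of groups $\cA(y,x_{s_1}\times\dots\times x_{s_r}\times x)$, over an index set independent of $x$ and $y$. Taking $x=\one$, we see that $\iota^*\fe^a$ is a bounded above complex of sums of representables. Its tensor product with $x$ need not be derived, and the formula identifies it with $\iota^*(\fe^a\times x)$.
\end{proof}

\begin{proposition}\label{Modules}
The tensor $\infty$-category obtained from $\D(\cB)$ by inverting $\epsilon$ is $\Mod_{\cZ}(\cP^{\bbZ})$. The functor $\iota_!$ becomes the free module functor, and $[\alpha]$ becomes the linear map $\cZ\otimes h_{(X,f)}\{n\}\ra\cZ$ defined by $\alpha$.
\end{proposition}

\begin{proof}
Let $\fe^\infty=\colim_a\fe^a$. Permutations act trivially on $\fe^a$ in the homotopy category, so $\epsilon\otimes\Id:\fe^a\ra\fe\otimes\fe^a$ is homotopic to the transition map. Testing against representables shows that $\epsilon\otimes\fe^\infty$ is an equivalence. Hence $\fe^\infty$ is an idempotent algebra, and inverting $\epsilon$ gives the category of $\fe^\infty$-modules.

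This category is generated by the image of $\cA$. On it, $\iota^*$ is thus conservative, preserves colimits, and satisfies the projection formula by lemma \ref{Proj}. A symmetric monoidal adjunction with these three properties identifies its target with the modules over the image of the unit \cite[Proposition 5.29]{MNN}, which here is $\iota^*\fe^\infty$. By (L2) this algebra is concentrated in degree zero, so it is determined by its $H^0$. This $H^0$ is $\cZ$, since cycle classes are natural and multiplicative up to homotopy.
\end{proof}

\subsection*{Step 3: Relations}

The moving lemma relation consists of the maps of lemma \ref{Loc}. After inverting it we have the $\pi_!\cZ$-modules in graded presheaves on $\Sm_S$. Omitting the free module functor from the notation, the other three relations invert the following maps.
\begin{itemize}
\item \emph{Homotopy.} The map $[X,\hat X]\ra[Y,\hat Y]$, where $X\subset Y$ is a closed immersion of codimension one in $\Sm_S$, and $\hat Y\subset Y$ is a closed subscheme such that $\hat X=X\times_Y\hat Y$ is smooth and $(\hat Y,\hat X)\simeq(\hat X\times\bbA^1,\hat X\times0)$.
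\item \emph{Excision.} The map $[U,Z]\ra[X,Z]$, where $U$ is an open subscheme containing $Z$.
\item \emph{Gysin.} The map $[P,X]\{d\}\ra X$, where $p:P\ra X$ is smooth and $X\subset P$ is a section of codimension $d$. It is induced by $[P,X]\ra[P,X]\otimes X\ra R_d\otimes X$, given by $(\Id,p)$ and the class of the cycle $X$.\footnote{The class is taken in $\pi_!\cZ^d$ until motivic equivalences have been inverted. Levine writes this relation as a $2\times2$ matrix with a moving lemma map as one entry; once that entry is invertible, the cones agree.}
\end{itemize}
Let $\cD$ be the tensor $\infty$-category obtained by inverting them. All the relations are maps between compact objects. By (L1), proposition \ref{Modules} and the Neeman--Thomason theorem \cite{Nee},
\begin{equation}\label{Compact}
\DML(S)^{\op}\text{ is the homotopy category of compact objects of }\cD.
\end{equation}

Given a commutative algebra $B$ in $\cC^{\bbZ}$ or $\cC^{\Sigma}$ and a map $t:T\ra B_1$, let $\Sp(B)$ be obtained from the $B$-modules by inverting $t:B\otimes T\{1\}\ra B$.

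\begin{proposition}\label{Relations}
The category $\cD$ is obtained from $\Sp(R)$ by inverting the homotopy relation.
\end{proposition}

\begin{proof}
Both categories are localizations of $\Mod_{\cZ}(\cP^{\bbZ})$, so we compare relations.

(a) \emph{Excision and Gysin hold in $\Sp(R)$.} Excision is clear. The Gysin map is natural for open subschemes of $X$, so by Mayer--Vietoris we may work locally on $X$. There is then an \'etale $X$-morphism from a neighbourhood of $X$ in $P$ to $\bbA^d\times X$, under which the preimage of $0\times X$ is $X$. By Nisnevich excision the Gysin map is identified with $t^{\otimes d}\otimes X$.

(b) \emph{In $\cD$, homotopy invariance and Zariski descent hold, and $t$ is invertible.} These follow from the homotopy relation for $\hat Y=Y=X\times\bbA^1$, from excision, and from the Gysin relation for $\bbA^1\ra S$. In particular $T$ is invertible in $\cD$.

(c) \emph{Nisnevich excision holds in $\cD$.} Let $w:X'\ra X$ be \'etale and let $Z\subset X$ be a closed subscheme with $Z'=w^{-1}Z\simeq Z$. We must show that $[X',Z']\ra[X,Z]$ is invertible.

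Suppose first that $Z$ is smooth. Applied to the fibres at $0$ and $1$ of the deformation to the normal bundle $N$, the homotopy relation gives $[X,Z]\simeq[N,Z]$, as in \cite[Part I, Ch. III]{Lev}. This zigzag is natural for $w$, and $w$ induces an isomorphism of normal bundles. This settles the smooth case.

In general, Zariski descent and excision allow us to take $X$ and $X'$ affine. Choose $g:X'\ra\bbA^m$ such that $i=(w,g):X'\ra X\times\bbA^m$ is a closed immersion. Subtracting from $g$ a lift to $X$ of $g|_{Z'}$, we may assume $g|_{Z'}=0$. Let $\Gamma\subset X'\times\bbA^m$ be the graph of $g$. It is open and closed in $(w\times\Id)^{-1}(iX')$; let $Y\subset X'\times\bbA^m$ be obtained by deleting the rest of this preimage. By the smooth case, the maps
\begin{gather*}
[Y,\Gamma]\ra[X\times\bbA^m,iX'],\\
[Y\setminus Z'\times0,\ \Gamma\setminus Z'\times0]\ra[X\times\bbA^m\setminus Z\times0,\ iX'\setminus Z\times0]
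\end{gather*}
are invertible. Passing to cones and using excision, so is
\[ [X'\times\bbA^m,Z'\times0]\ra[X\times\bbA^m,Z\times0]. \]
This is our map tensored with the invertible object $T^{\otimes m}$.
\end{proof}

\part{}\label{PartII}

\section{Relative cycles and finite correspondences}\label{SecCycles}

Let $\cK_n=\Ztr[(\bbP^1,\infty)^{\wedge n}]$, regarded as a presheaf without transfers. With the external product and the permutations of coordinates, $\cK$ is a commutative algebra in $\cC^{\Sigma}$. The graph of the identity of $\bbP^1$ gives $t:T\ra\cK_1$. Let $\nu:\Sigma\ra\bbZ$ be the cardinality. This section proves the following theorem.

\begin{theorem}\label{Algebras}
There is an equivalence $\cK\simeq\nu^*R$ of commutative algebras in $\cC^{\Sigma}$ under which the two maps $t$ are homotopic.
\end{theorem}

\subsection{Germs along the zero section}

Let $\square=(\bbA^1,\Id\amalg0\amalg1)\in\cL$, so that $\square^m$ is $\bbA^m$ together with all its faces. Two maps $F\ra F'$ which are the ends of a map $F\ra F'(-\times\square)$ have the same image under $\lambda$.

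A \emph{neighbourhood} of $X\times0$ in $X\times\bbA^n$ is an \'etale map $V\ra X\times\bbA^n$ in $\Sm_S$ with a lift $\sigma:X\ra V$ of the zero section. For an abelian presheaf $F$ on $\cL$ put
\[ J_nF(X,f)=\colim_VF(V,f_V), \]
where $f_V:X'\times_XV\ra V$ is the base change of $f$. The colimit is filtered, so $J_n$ is exact. The projections $V\ra X$ give a natural map $\eta_F:F\ra J_nF$.

\begin{lemma}\label{Germs}
The map $\eta_F$ is a motivic equivalence.
\end{lemma}

\begin{proof}
Write $J=J_n$. For presheaves coming from $\Sm_S$ we may restrict along $\sigma$, which gives a natural map $J\pi^*\ra\pi^*$. The composite $JF\ra J\pi^*\pi_!F\ra\pi^*\pi_!F$ yields a natural map $\rho_F:\lambda JF\ra\lambda F$ with $\rho_F\circ\lambda\eta_F=\Id$.

Consider the morphism
\[ \bbA^1\times\bbA^n\times\bbA^n\ra\bbA^n,\qquad(\tau,v,v')\mapsto(1-\tau)v+\tau v'. \]
It is smooth, as are its restrictions to $\tau=0$ and $\tau=1$, and it preserves zero sections. Pull-back along it is thus a map $JF\ra J_{2n}F(-\times\square)$. There is also a natural map $J_{2n}F\ra JJF$. Indeed, a neighbourhood $V$ in $X\times\bbA^{2n}$ gives the neighbourhood $V_1=V|_{v'=0}$ of $X\times0$, and the pull-back of $V$ to $V_1\times\bbA^n$ is a neighbourhood of $V_1\times0$. The composite is a homotopy between $J(\eta_F)$ and $\eta_{JF}$. By naturality of $\rho$,
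\[ \lambda\eta_F\circ\rho_F=\rho_{JF}\circ\lambda J(\eta_F)=\rho_{JF}\circ\lambda\eta_{JF}=\Id.\qedhere \]
\end{proof}

Put $\cQ_n(X)=\colim_V\cZ^n(V/X)$, the group of germs of cycles which are quasi-finite over $X$. Such cycles are in good position with respect to every $f_V$. By lemma \ref{Rel}, $\cQ_n$ is therefore the subpresheaf of $J_n\cZ^n$ formed by the germs having a representative whose support is quasi-finite over $X$. Taking the germ at the origin of a finite correspondence defines a map $\cK_n\ra\cQ_n$. The next lemma is a variant of an argument of Voevodsky \cite[Lecture 16]{MVW}.

\begin{lemma}\label{Finite}
The map $\cK_n\ra\cQ_n$ is a motivic equivalence.
\end{lemma}

\begin{proof}
Let $P=(\bbP^1)^n$. The map $\cK_n\ra\Ztr[P]/\Ztr[P\setminus0]$ is a motivic equivalence, since $T^{\otimes n}\simeq[P,0]$ and forgetting transfers preserves motivic equivalences. We show that $\Ztr[P]/\Ztr[P\setminus0]\ra\cQ_n$ is an isomorphism on Nisnevich sheaves. It is injective, because a cycle has zero germ exactly when its support misses $X\times0$.

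Let $\beta\in\cZ^n(V/X)$ and $x\in X$. If $\sigma(x)\notin|\beta|$, the germ of $\beta$ vanishes near $x$. Otherwise, over the henselization of $X$ at $x$, the connected component $Z$ of $|\beta|$ through $\sigma(x)$ is finite and local, and the other components miss the section $\sigma$. The map $Z\ra X\times P$ is finite and unramified, with trivial residue extension at the only closed point, so it is a closed immersion. Replace $X$ by a Nisnevich neighbourhood of $x$ and shrink $V$. We may then assume that $|\beta|$ is finite over $X$, embeds in $X\times P$, and is the whole preimage of its image. The push-forward of $\beta$ is now a finite correspondence with germ $\beta$.
\end{proof}

\subsection{The moving lemma}

For an abelian presheaf $F$ on $\cL$, let $\partial_i^0,\partial_i^1$ be the restrictions to the faces $y_i=0,1$ of the cube, and put
\[ C_mF=\bigcap_i\ker\partial_i^0\subset F(-\times\square^m),\qquad\partial=\sum_i(-1)^i\partial_i^1. \]
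Since $C_mF$ is a natural direct summand of $F(-\times\square^m)$, the functor $C_*$ is exact. Call $X$ \emph{small} if it is affine and has an \'etale map to some $\bbA^d$.

\begin{lemma}\label{Criterion}
If $C_*F(X,f)$ is acyclic whenever $X$ is small, then $\lambda F=0$.
\end{lemma}

\begin{proof}
Multiplication $\square^2\ra\square$ maps each face flatly to a face, so it is a morphism of $\cL$. Scaling $y_1$ is thus a homotopy from $0$ to the identity of $C_mF$ for $m\geq1$. Hence $\lambda F\simeq\lambda C_*F$.

Give $\cL$ the topology whose covers are the families $(U_i,f_{U_i})\ra(X,f)$ with $(U_i)$ an open cover. The cohomology sheaves of $C_*F$ vanish. Our schemes are noetherian of finite dimension, so the sheafification of $C_*F$ is zero. For every motivically local complex $G$ on $\Sm_S$, the complex $\pi^*G$ satisfies descent for this topology. So every map $C_*F\ra\pi^*G$ is null, which means $\lambda C_*F=0$.
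\end{proof}

The next lemma replaces the usual general position argument. Its exponents are those of Nagata's proof of Noether normalization; a related construction appears in \cite{DKL}.

\begin{lemma}\label{Nagata}
Let $B$ be a noetherian affine scheme, and $E\subset\bbA_B^r\times_B\bbA_B^n$ a constructible set whose fibres over $B$ have dimension at most $r$. There is $\theta\in\bbZ[v_1,\dots,v_n]^r$ with $\theta(0)=0$ such that $\{v:(\theta(v),v)\in E_b\}$ is finite for every geometric point $b$ of $B$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $u_1,\dots,u_r$ be the first coordinates. The set $E$ is defined by finitely many polynomials. By B\'ezout's theorem some $N\geq1$ bounds the degrees of the irreducible components of the closures of all the $E_b$. Put
\[ \theta_r(v)=\sum_{j=1}^nv_j^{(N+1)^j}. \]

Over any algebraically closed field, the graph $u_r=\theta_r(v)$ in $\bbA^{1+n}$ contains no irreducible curve of degree at most $N$. Indeed, on such a curve some $v_j$ has a pole at some place, and each coordinate has a pole of order at most $N$ there. If the $j$-th term of $\theta_r$ has a pole, its order lies between $(N+1)^j$ and $N(N+1)^j$. These ranges are disjoint, so $u_r$ would have a pole of order greater than $N$.

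It follows that the hypersurface $u_r=\theta_r(v)$ of $\bbA^{r+n}$ contains no variety of dimension $r$ and degree at most $N$. Otherwise the closure of its projection to the coordinates $(u_r,v)$ would have positive dimension and degree at most $N$, and hyperplane sections would give a curve as above. So $E\cap\{u_r=\theta_r(v)\}$ is a constructible subset of $\bbA_B^{r-1}\times_B\bbA_B^n$ with fibres of dimension at most $r-1$, and the induction hypothesis applies.
\end{proof}

\begin{proposition}\label{Moving}
If $X$ is small, then $C_*\cQ_n(X)\ra C_*J_n\cZ^n(X,f)$ is a quasi-isomorphism for every $f$. Hence $\cQ_n\ra J_n\cZ^n$ is a motivic equivalence.
\end{proposition}

\begin{proof}
The second assertion follows from the first by lemma \ref{Criterion}. For the first we use an induction over faces modelled on Suslin's equidimensionality theorem \cite{Sus}.

Fix an \'etale map $X\ra\bbA^d$. Let $B_k=(X,f)\times\square^k$, with its \'etale map $c_k:B_k\ra\bbA^{d+k}$. Let $\alpha_0\in C_mJ_n\cZ^n(X,f)$ have boundary in $\cQ_n$. We must show that $\alpha_0$ is a boundary modulo $C_m\cQ_n$.

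Choose a representative of $\alpha_0$, and let $E_m\subset\bbA^{d+m}\times\bbA^n$ be the image of its support. For $k<m$ let $E_k\subset\bbA^{d+k}\times\bbA^n$ be the union of the preimages of $E_m$ under the $k$-dimensional faces of $\square^m$. These sets are constructible. Since $\alpha_0$ is in good position with respect to the faces, the fibres of $E_k$ over $S$ have dimension at most $d+k$.

\smallskip
(a) \emph{The translations.} For $k\leq m$ we construct maps $\phi_k:B_k\times\bbA^1\times\bbA^n\ra\bbA^{d+k}$ such that:
\begin{itemize}
\item[(i)] $\phi_k(b,\tau,v)=c_k(b)$ when $\tau=0$ and when $v=0$;
\item[(ii)] $\phi_k\circ\kappa=\kappa\circ\phi_{k-1}$ for each codimension one face $\kappa$ of $\square^k$;
\item[(iii)] $\{v:(\phi_k(b,\tau,v),v)\in E_k\}$ is finite for each geometric point $(b,\tau)$ with $\tau\neq0$.
\end{itemize}
Suppose this is done below $k$. Condition (ii) prescribes $\phi_k-c_k$ on the faces, compatibly on their intersections. Linear interpolation in each $y_i$ in turn gives a map $\phi'$ satisfying (i) and (ii); for $k=0$ take $\phi'=c_0$. Put $a=\tau\prod_iy_i(1-y_i)$. Apply lemma \ref{Nagata}, over the open subscheme $a\neq0$ of $B_k\times\bbA^1$, to the set
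\[ \{(b,\tau,u,v):(\phi'(b,\tau,v)+au,\,v)\in E_k\}, \]
whose geometric fibres are isomorphic to those of $E_k$. Let $\phi_k=\phi'+a\theta(v)$. Then (i) and (ii) still hold, and (iii) holds where $a\neq0$. On the faces, (iii) follows from (ii) and $\kappa^{-1}E_k\subset E_{k-1}$.

\smallskip
(b) \emph{The homotopy.} Let $G_k\subset J_n\cZ^n(B_k)$ be the subgroup of germs having a representative $(V,\alpha)$ whose support maps into $E_k$. These groups are stable under restriction to faces, and $\alpha_0\in G_m$. Given such a representative, form the fibre product
\[ V'=(B_k\times\bbA^1\times\bbA^n)\times_{\bbA^{d+k}\times\bbA^n}V \]
along the map $(\phi_k,v)$, and let $\Phi:V'\ra V$ be the projection. By (i), the scheme $V'$ is a neighbourhood of $B_{k+1}\times0$, where $\tau$ is taken as the last coordinate of the cube. Also by (i), its fibre at $\tau=0$ contains $V$ as an open and closed subscheme through which the section passes. We delete the rest of this fibre.

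Let $W=\Phi^{-1}|\alpha|$. Over $\tau\neq0$, the set $W$ is quasi-finite over $B_{k+1}$ by (iii). Over $\tau=0$ it is $|\alpha|$. Now let $Y$ be the product of $X'$ with a face of $\square^{k+1}$. The preimage of $W$ in $Y\times_{B_{k+1}}V'$ has codimension at least $n$ in each fibre over $S$. For the part where $\tau\neq0$ this follows from quasi-finiteness over $Y$, and for the part where $\tau=0$ from the good position of $\alpha$. Hence $\Phi^*\alpha$ is defined and gives a germ
\[ H(\alpha)\in J_n\cZ^n(B_{k+1}). \]
The construction is compatible with refinement of $V$, so $H$ is a well defined additive map on $G_k$. By (ii) it commutes with $\partial_i^0$ and $\partial_i^1$ for $i\leq k$. The description of $W$ shows that
\[ \partial^0_{k+1}H(\alpha)=\alpha,\qquad\partial^1_{k+1}H(\alpha)\in\cQ_n,\qquad H(G_k\cap\cQ_n)\subset\cQ_n. \]

\smallskip
(c) \emph{Conclusion.} Let $H'(\alpha)=H(\alpha)-\mathrm{pr}^*\alpha$, where $\mathrm{pr}$ forgets $\tau$. Then $H'(\alpha_0)$ lies in $C_{m+1}$, and
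\[ \partial H'(\alpha_0)=H'(\partial\alpha_0)+(-1)^{m+1}\big(\partial^1_{m+1}H(\alpha_0)-\alpha_0\big). \]
Both $H'(\partial\alpha_0)$ and $\partial^1_{m+1}H(\alpha_0)$ lie in $C_m\cQ_n(X)$, as required.
\end{proof}

\subsection{Comparison of the two algebras}

\begin{proof}[Proof of theorem \ref{Algebras}]
The external product of germs makes $(J_n\cZ^n)_n$ a commutative monoid in symmetric sequences of abelian presheaves on $\cL$, where $\mathfrak S_n$ permutes the coordinates of $\bbA^n$. The maps
\[ \pi^*\cK_n\longrightarrow J_n\cZ^n\xleftarrow{\ \eta\ }\cZ^n \]
are morphisms of commutative monoids, with trivial actions on the right. They are motivic equivalences by lemmas \ref{Germs} and \ref{Finite} and proposition \ref{Moving}. Applying the symmetric monoidal functor $\lambda$ gives $\cK\simeq\nu^*R$.

Let $z$ be the coordinate of $\bbP^1$. In $J_1\cZ^1(\bbP^1,\Id\amalg\infty)$ the two classes $t$ are the germs of the divisors $z=v$ and $z=0$. The divisor $z=\tau v$ misses $z=\infty$ and is a homotopy between them.
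\end{proof}

\section{Comparison of triangulated categories}\label{SecComp}

It remains to pass from $\bbZ$-graded modules to symmetric spectra. The argument combines Voevodsky's cyclic permutation trick with a standard device for symmetric spectra; see \cite{Hov} for both.

\begin{proposition}\label{Graded}
The symmetric monoidal functor $\Sp(\nu^*R)\ra\Sp(R)$ induced by $M\mapsto R\otimes_{\nu_!\nu^*R}\nu_!M$ is an equivalence.
\end{proposition}

\begin{proof}
Let $I=T\{1\}$. For a module $M$ over either algebra, put
\[ \Theta M=\colim_k\Homi(I^{\otimes k},M), \]
with transition maps given by $t$. The module $M$ is local when $M\ra\Homi(I,M)$ is an equivalence, that is, when $M_n\simeq\Homi(T,M_{n+1})$ for all $n$. Every map from $M$ to a local module factors through $\Theta M$. So $M$ vanishes in the localization if $\Theta M=0$.

For $R$-modules the converse holds. The cyclic permutation of $T^{\otimes3}=[\bbA^3,0]$ is a product of elementary matrices, hence homotopic to the identity. As the symmetry of $\bbZ$ is trivial, even permutations act trivially on $I^{\otimes k}$ in the homotopy category of $\cC^{\bbZ}$. For $k$ even, applying $t$ to the first or to the last factor of $I^{\otimes k+1}$ thus gives homotopic maps. Testing against compact objects, we conclude that $\Theta M$ is local. Now suppose that $M$ vanishes in the localization. Then $M\ra\Theta M$ is null, so every map from a compact object to $M$ is killed by a power of $t$. Applying this to the objects $K\otimes I^{\otimes k}$, with $K$ compact, gives $\Theta M=0$.

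The right adjoint $\nu^*$ preserves local modules and commutes with colimits and with $\Theta$. By the above it commutes with localization. So $\nu^*:\Sp(R)\ra\Sp(\nu^*R)$ preserves colimits. It is conservative, since a local module vanishing in degrees $n\geq0$ is zero. Since $\nu^*(R\otimes X)=\nu^*R\otimes X$, the unit of the adjunction is invertible on $\nu^*R\otimes X$ for $X\in\Sm_S$. It is then invertible on the tensor products of these objects with powers of the invertible object $I$, and these generate.
\end{proof}

\begin{theorem}\label{Main}
There is a triangulated tensor equivalence $\Xi:\DML(S)^{\op}\ra DM_{gm}(S)$ with $\Xi(\bbZ_X(n))\simeq M(X)(-n)$, naturally in $X\in\Sm_S$.
\end{theorem}

\begin{proof}
Proposition \ref{Graded}, theorem \ref{Algebras} and proposition \ref{Transfers} give symmetric monoidal equivalences
\[ \Sp(R)\simeq\Sp(\nu^*R)\simeq\Sp(\cK)\simeq DM(S) \]
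compatible with the functors from $\cC$. They send $X$ to $M(X)$, and $\one\{1\}$, which is inverse to $T$, to $\bbZ(-1)[-2]$.

The homotopy relation holds in $DM(S)$. Indeed, in the notation of step 3, the subschemes $\hat X\subset X$ and $\hat Y\subset Y$ have the same codimension $c$ and $\hat X=X\times_Y\hat Y$. So the normal bundle of $\hat Y$ restricts to that of $\hat X$. The purity and Thom isomorphisms (\cite[\S3, 2.23]{MV}, \cite[\S11.3]{CD}) are natural for such a square. They identify the map with $M(\hat X)(c)[2c]\ra M(\hat X\times\bbA^1)(c)[2c]$, which is invertible.

Hence $\cD\simeq DM(S)$ by proposition \ref{Relations}. By (\ref{Compact}), passing to compact objects gives $\Xi$. It sends $\bbZ_X(n)[2n]$ to $M(X)(-n)[-2n]$ and reverses shifts, which gives the stated formula.
\end{proof}

\begin{corollary}\label{Covariant}
\begin{enumerate}
\item For $X\in\Sm_S$ and $m,n\in\bbZ$, Levine's motivic cohomology $\Hom_{\DML(S)}(\one,\bbZ_X(n)[m])$ is isomorphic to $\Hom_{DM(S)}(M(X),\bbZ(n)[m])$.
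\item Let $\Lambda$ be a subring of $\bbQ$. There is a covariant triangulated tensor equivalence $\Upsilon$ between the subcategories of dualizable objects of $\DML(S,\Lambda)$ and $DM_{gm}(S,\Lambda)$, with $\Upsilon(\bbZ_X(n))\simeq M(X)^*(n)$ whenever $M(X)$ is dualizable.
\item For every $S$, the functor $\Upsilon$ restricts to an integral equivalence $\DML(S)^{\mathrm{pr}}\simeq DM_{gm}(S)^{\mathrm{pr}}$ of the thick subcategories generated by the twisted motives of smooth projective schemes. For every field $F$ whose exponential characteristic is invertible in $\Lambda$, it is an equivalence $\DML(F,\Lambda)\simeq DM_{gm}(F,\Lambda)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion is immediate. For the second, tensor the morphisms with $\Lambda$, take pseudo-abelian hulls, and put $\Upsilon(\Gamma)=\Xi(\Gamma)^*$. For the third, a smooth projective $X$ of relative dimension $d$ has dual $M(X)(-d)[-2d]$ \cite[\S11.3--11.4]{CD}. Over a field, all smooth schemes are dualizable once the exponential characteristic is inverted \cite[Theorem 3.2.1]{EK}.
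\end{proof}

\begin{remark}\label{NoDual}
Theorem \ref{Main} cannot be stated with duals in general. Let $F$ be a perfect field, $S=\bbA^1_F$ and $U=S\setminus0$, and let $C$ be the cone of $M(U)\ra\bbZ$. Then $M(U)\otimes C=0$. If $M(U)$ were dualizable, we would have $M(U)^*\otimes C=0$, so the map $C\ra M(U)[1]$ would vanish. Restriction $H^1(S,\bbZ(1))\ra H^1(U,\bbZ(1))$ would then be onto. But this map is $F^\times\ra F[z,z^{-1}]^\times$. Over a perfect field of positive characteristic, the integral statement with duals is by theorem \ref{Main} equivalent to the rigidity of $DM_{gm}(F)$, which we do not address.
\end{remark}

\appendix
\section*{Appendix}
\setcounter{section}{1}\setcounter{subsection}{0}\setcounter{theorem}{0}

\subsection{Relative cycles}\label{AppCycles}

We recall some facts from \cite{SV}; see also \cite[Appendix A]{Lev}. Let $X$ be smooth over a reduced noetherian scheme $S$. Let $\alpha$ be a cycle of codimension $n$ on $X$ whose components dominate components of $S$ and whose support has codimension at least $n$ in every fibre. Then $\alpha\in\cZ^n(X/S)$ if and only if its generic fibres extend to a family of integral cycles $\alpha_s$ on $X_s$, indexed by the field-valued points of $S$, which is compatible with field extensions and with specialization along discrete valuation rings. This family is unique, and base change is given by reindexing it.

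The cycle $\alpha$ is in \emph{good position} with respect to a map $p:Y\ra X$ of smooth $S$-schemes if $p^{-1}|\alpha|$ has codimension at least $n$ in every fibre of $Y\ra S$. The family $(p_s^*\alpha_s)$ then defines $p^*\alpha$, since pull-back commutes with specialization \cite[\S20.3]{Ful}. External products are also computed fibrewise. Finite correspondences from $X$ to a scheme $Y$ of relative dimension $n$ are the elements of $\cZ^n(X\times Y/X)$ with support finite over $X$.

\begin{lemma}\label{Rel}
Let $V\ra X$ be a smooth morphism in $\Sm_S$. Then $\cZ^n(V/X)$ is the subgroup of $\cZ^n(V/S)$ formed by the cycles whose support has codimension at least $n$ in the fibres of $V\ra X$. Base change along a map $Y\ra X$ of $\Sm_S$ is pull-back along $Y\times_XV\ra V$, and the inclusion respects external products.
\end{lemma}

\begin{proof}
Let $\alpha\in\cZ^n(V/S)$ satisfy the support condition. For a field-valued point $x$ of $X$ over $s$, let $\alpha_x$ be the pull-back of $\alpha_s$ along $V_x\ra V_s$. This family is compatible with specialization, so $\alpha\in\cZ^n(V/X)$.

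Conversely, let $\alpha\in\cZ^n(V/X)$, and let $\alpha_s$ be its base change along $X_s\ra X$. For a discrete valuation ring $O$ over $S$, the scheme $X_O$ is regular. Base change from $X_O$ to its special fibre is therefore given by the Tor formula \cite[3.5.8]{SV}, and so it is the specialization map. Hence $\alpha\in\cZ^n(V/S)$.

The last two assertions may be checked on the cycles $\alpha_x$. There they follow from the functoriality of pull-back and its compatibility with products.
\end{proof}

\subsection{Modules over motivic cohomology}\label{AppModules}

Let $\cS(S)=\Sp(\mathrm{Sym}(T\{1\}))$ be the stable $\bbA^1$-derived category, modelled on symmetric spectra. Let $\gamma^*:\cS(S)\rightleftarrows DM(S):\gamma_*$ be the adjunction which adds and forgets transfers. Forgetting transfers preserves stable motivic equivalences, so the ring spectrum $\cK$ represents $H=\gamma_*\bbZ$ \cite[6.3.9, 11.2.16, 11.2.17]{CD}. Thus $\Sp(\cK)=\Mod_H(\cS(S))$, and $\gamma^*$ factors through a symmetric monoidal functor $\varphi^*:\Sp(\cK)\ra DM(S)$.

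The following statement is due to R\"ondigs and {\O}stv{\ae}r \cite{RO} over fields of characteristic zero. For versions with the residue characteristics inverted, see \cite{HKO,CDInt,Zha}. Since we need it integrally, we give a proof.

\begin{proposition}\label{Transfers}
The functor $\varphi^*$ is an equivalence.
\end{proposition}

\begin{proof}
The same construction applies over each $Y\in\Sm_S$, where $H$ is replaced by its restriction to $Y$. The functor $\varphi^*$ commutes with pull-backs and with $f_\sharp$ for smooth $f$. Its right adjoint $\varphi_*$ is conservative and commutes with colimits and direct images. Call an $H$-module $E$ \emph{good} if $E\ra\varphi_*\varphi^*E$ is invertible. Good modules form a localizing subcategory, stable under tensor product with invertible objects. It suffices to show that $H\otimes X$ is good for all $X\in\Sm_S$.

(a) \emph{If $U\subset Y$ is open, then $H\otimes U$ is good over $Y$.} It is enough to see that
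\[ \Ztr[W]\otimes\bbZ[U]\ra\Ztr[W\times_YU] \]
is an isomorphism of Nisnevich sheaves on $\Sm_Y$ for $W=(\bbP^1_Y)^n$. Indeed $\bbZ[U]$ is flat, so the unit is then a levelwise equivalence of spectra. Take the stalk at a point $x$ of a smooth $Y$-scheme $X$. If $x$ lies over $U$, the map is the identity. Otherwise the left side vanishes. So does the right side: the support of a finite correspondence from $X$ to $W\times_YU$ has closed image in $X$, and this image lies over $U$, so it misses a neighbourhood of $x$.

(b) \emph{For $p:\bbP^N\ra S$, the functor $p_\sharp$ preserves good modules.} The purity map $p_\sharp\ra p_*(\mathrm{Th}(T_p)\otimes-)$ is invertible for $H$-modules (\cite{Ayo}, \cite[\S2.4, \S7.2]{CD}) and in $DM$ \cite[\S11.3, 11.4.5]{CD}. It is built from exchange maps and from the direct image $\delta_*$ along the diagonal of $\bbP^N$. Both theories satisfy localization for closed immersions of smooth $S$-schemes \cite[\S11.4]{CD}, so $\varphi^*$ commutes with $\delta_*$ and is compatible with the purity maps. Hence the exchange map $\varphi^*p_*\ra p_*\varphi^*$ is invertible. The unit at $p_*E$ is then the image under $p_*$ of the unit at $E$. So $p_*$ preserves good modules, and so does $p_\sharp$, as $\mathrm{Th}(T_p)$ is invertible.

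(c) By (a) and (b), the module $H\otimes U$ is good over $S$ for every open $U\subset\bbA^N$. Suppose that $X\in\Sm_S$ is closed in such a $U$, with trivial normal bundle of rank $c$. Then $X\otimes T^{\otimes c}\simeq[U,X]$ by homotopy purity \cite[\S3, 2.23]{MV}, so $H\otimes X$ is good. This condition on $X$ passes to open subschemes and holds locally on any smooth $S$-scheme. Mayer--Vietoris completes the proof.
\end{proof}

\end{document}
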